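\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Kl}{\mathrm{Kl}}

\begin{document}
\title[Large values of twisted automorphic $L$-functions]{The Bondarenko--Seip bound for twisted automorphic $L$-functions, with prescribed argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet twists of any cuspidal automorphic $L$-function over $\mathbb Q$ take values of Bondarenko--Seip size on the critical line, with any prescribed argument. In degrees two and three we find such values at the central point. We also prove that prescribing the argument of a large value on the critical line costs at most a factor $O((\log t)^2)$.
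\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Setup}

Write $\log_j$ for the $j$-fold iterated logarithm. Soundararajan's resonance method \cite{S08} produces values of size $\exp(c\sqrt{\log C/\log_2C})$ in very general families of $L$-functions of conductor $C$. Hough \cite{Hough} showed that $\zeta$ takes such values with any given argument, and Peyrot \cite{Peyrot} did the same for Hecke--Maass $L$-functions. More is known for $|\zeta|$. Bondarenko and Seip \cite{BS} found values $\exp(c\cL(T))$ at heights up to $T$, where
$$\cL(x):=\sqrt{\frac{\log x\,\log_3x}{\log_2x}},$$
and de la Bret\`eche and Tenenbaum \cite{BT} allowed any $c<\sqrt2$. These proofs discard the off-diagonal terms by positivity, which excludes cusp forms; see \cite{AP} and \cite[\S7]{S22}. In this paper we reach this size unconditionally, with the same constant and with a prescribed argument, for the twists of an arbitrary cusp form.

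Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\mathbb Q$, of conductor $q_\pi$. For a primitive character $\chi$ of modulus prime to $q_\pi$ we have
$$L(\pi\otimes\chi,s)=\sum_{m\ge1}\frac{\lambda(m)\chi(m)}{m^s}\qquad(\Re s>1).$$
Our results are stronger when, for some $A>0$,
\begin{equation}\label{fourth}
\sum_{p\le x}\frac{|\lambda(p)|^4}{p}\ll(\log x)^A .
\end{equation}
This holds whenever $\pi$ satisfies the Ramanujan conjecture. It also holds for $n\le2$, by Rankin--Selberg theory for the Gelbart--Jacquet lift \cite{GJ}, and so for every Hecke--Maass form.

\begin{thm}\label{thm1}
Let $\pi$ be of any degree, let $0<\kappa<1$ and let $c<\sqrt{2\kappa}$. There is an unbounded set of numbers $Q$ with the following property. Given $\theta\in\R$ and $|T|\le Q$, all but at most $Q^\kappa$ primes $q\in[Q,2Q]$ admit a primitive character $\chi$ modulo $q$ and a real $t=T+O(\log_2q)$ with
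$$\arg L\left(\pi\otimes\chi,\tfrac12+it\right)\equiv\theta\pmod{2\pi},\qquad \log\left|L\left(\pi\otimes\chi,\tfrac12+it\right)\right|\ge c\,\cL(q).$$
If \eqref{fourth} holds, every sufficiently large $Q$ has this property.
\end{thm}

In low degree we can take $t=0$.

\begin{thm}\label{thm2}
Let $I\subset\R/2\pi\Z$ be a non-empty open arc, and consider the conditions
\begin{equation}\label{central}
\arg L\left(\pi\otimes\chi,\tfrac12\right)\in I,\qquad \log\left|L\left(\pi\otimes\chi,\tfrac12\right)\right|\ge c\,\cL(q)
\end{equation}
on a primitive character $\chi$ modulo $q$.
\begin{enumerate}
\item[(i)] Let $\pi$ come from a holomorphic or Maass newform with trivial nebentypus, and let $c<1/2$. For every large $Q$, all but at most $Q^{1/4}$ primes $q\in[Q,2Q]$ admit a character satisfying \eqref{central}.
\item[(ii)] Let $n=3$ and $c<1/\sqrt6$. Then infinitely many $q$ admit a character satisfying \eqref{central}.
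\end{enumerate}
\end{thm}

For the family in (i), Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and Sawin \cite{BFKMMS} obtained $\log|L|\gg\sqrt{\log q/\log_2q}$ for every large prime $q$, with the argument controlled modulo $\pi$.

The argument in Theorem \ref{thm1} is fixed by a lemma in complex analysis. The same lemma reduces the problem of Hough and Peyrot, in every degree, to the problem with no condition on the argument.

\begin{thm}\label{thm3}
Let $t$ be large and suppose that $|L(\pi,\frac12+it)|\ge(\log t)^3$. For every $\theta\in\R$ there is $t'=t+O(\log_2t)$ such that
$$\arg L\left(\pi,\tfrac12+it'\right)\equiv\theta\pmod{2\pi},\qquad \left|L\left(\pi,\tfrac12+it'\right)\right|\gg\frac{|L(\pi,\frac12+it)|}{(\log t)^2}.$$
In particular, if $0<\beta<1$, $c<\sqrt{2(1-\beta)}$ and $T$ is large, then for every $\theta$ there is $t\in[T^\beta,T]$ at which $e^{-i\theta}\zeta(\frac12+it)$ is real and exceeds $\exp(c\cL(T))$.
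\end{thm}

Yang and Zhao \cite{YZ} treated the real part of $\zeta$ with the constant $1$ and asked whether $\sqrt2$ is possible. Theorem \ref{thm3} gives $\sqrt2$ on every ray.

Several ingredients come from earlier work. The resonator is modelled on those of \cite{BS,BT}. The device that replaces positivity is to average over prime moduli and count prime divisors. It is due to Dong, Yang, Zhao and Zhou \cite{DYZZ}, who used it, with an entropy bound for the resonator, to find small values of Dirichlet $L$-functions for $1/2<\sigma\le1$; see \cite{Small} for small central values. Under the generalized Riemann hypothesis, long resonators have also been used in quadratic families \cite{DM,DL}. We detect the angle modulo $\pi$ by the root number as in \cite{Hough,BFKMMS}, and in degree three we use factorable moduli as Luo \cite{Luo} does.

We do not obtain the size $\exp(c\cL(T))$ for a single cusp form as $t$ alone varies. The average over the modulus is essential to our proof, and we know no archimedean substitute for it.

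\subsection{Outline of proof}

Let $Q$ be large, let $\theta\in[0,2\pi]$, and let $\cQ$ be a set of primes in $[Q,2Q]$. We use characters modulo $\ell q$ with $q\in\cQ$, in one of three settings, each with an exponent $\nu$.
\begin{itemize}
\item[(A)] $\pi$ is arbitrary, $\ell=1$, $|\cQ|\ge Q^\kappa$, $|T|\le Q$ and $\nu=\kappa$.
\item[(B)] $\pi$ is as in Theorem \ref{thm2}(i), $\ell=1$, $|\cQ|\ge Q^{1/4}$, $T=0$ and $\nu=1/8$.
\item[(C)] $n=3$, $\ell$ is a prime in $[Q^{1/5},2Q^{1/5}]$, $T=0$ and $\nu=1/10$. The set $\cQ$ lies in one residue class modulo $\ell$ and $|\cQ|\gg Q^{4/5}/\log Q$. Such a set exists by the pigeonhole principle.
\end{itemize}
With $\sum^+$ denoting a sum over even primitive characters, put
$$\E[F]:=\frac1{|\cQ|}\sum_{q\in\cQ}\frac{2}{\varphi(\ell q)}\sideset{}{^+}\sum_{\chi\bmod\ell q}F(\chi),\qquad D(\chi):=\sum_{m\ge1}\frac{\lambda(m)\chi(m)}{m^{1/2+iT}}U_q(m).$$
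The cutoff $U_q$ depends on the setting. In (A) we let $\Delta=\log Q/\log_2Q$ and
\begin{equation}\label{UA}
U_q(m):=\frac1{2\pi i}\int_{(1)}m^{-s}e^{\Delta(s+s^2)}\frac{ds}{s}.
\end{equation}
In (B) and (C) we let $\gamma(s)$ be the archimedean factor of $\pi$ and
$$U_q(m):=\Phi\left(\frac{m}{\sqrt{q_\pi(\ell q)^n}}\right),\qquad \Phi(y):=\frac1{2\pi i}\int_{(1)}y^{-s}e^{s^2}\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\frac{ds}s .$$
In these two settings the approximate functional equation \cite[Theorem 5.3]{IK} and the formula for the root number of a twist \cite{BR} give
\begin{equation}\label{afe}
L\left(\pi\otimes\chi,\tfrac12\right)=D(\chi)+\omega(\chi)\overline{D(\chi)},\qquad \omega(\chi)=\eta_q\,\chi(q_\pi)g(\chi)^n .
\end{equation}
Here $g(\chi)$ is the Gauss sum normalized to have modulus one, and $\eta_q$ has modulus one and does not depend on $\chi$.

Fix $0<\xi<\nu/10$, and set $N=Q^{\nu-\xi}$ and $J=\log_2N$. For primes with $\lambda(p)\ne0$ write
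$$b_p:=\frac{|\lambda(p)|^2}{p},\qquad j_p:=\log\frac1{b_p}-J,$$
and put
$$\cP:=\{p:\ J^\xi\le j_p\le J^{1-\xi}\},\qquad \Sigma(J):=\sum_{p\in\cP}\frac{b_p}{j_p}.$$
Selecting the primes by the size of $b_p$ lets us dispense with the Ramanujan conjecture. We call $N$ \emph{admissible} if $\Sigma(J)\ge(1-3\xi)(\log J)/J$. By Lemma \ref{adm} below, the admissible $N$ form an unbounded set, which contains every large $N$ if \eqref{fourth} holds.

\begin{prop}\label{prop1}
Let $N$ be large and admissible. There are weights $W(\chi)\ge0$ and a number $M\ge\exp((\sqrt2-4\xi)\cL(N))$ such that
\begin{equation}\label{mom0}
\E[W]\ll1,\qquad \E[WD]=e^{i\theta}M+O(1).
\end{equation}
In settings {\rm(B)} and {\rm(C)} we also have, for some constant $A$ and all integers $k\neq0$,
\begin{equation}\label{momk}
\E[W\omega^kD]\ll|k|^A .
\end{equation}
\end{prop}

The weight is a linear combination of values $\bar\chi(u/v)$ in which $u$ and $v$ exceed every power of $Q$. For a single $q$ we cannot control the congruences $mv\equiv\pm u\pmod q$. However, a non-zero integer $mv\mp u$ is divisible by very few primes of $\cQ$. It is therefore enough that the coefficients of $W$ have small $\ell^1$ norm.

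We now deduce the first two theorems, taking $Q$ such that $N$ is admissible.

\begin{proof}[Proof of Theorem \ref{thm1}]
It suffices to show that every set $\cQ$ as in (A) contains a prime with the required property. By \eqref{mom0}, some $\chi$ has $|D(\chi)|\gg M$. Moving the contour in \eqref{UA} to $\Re s=x_0:=1/\log Q$ gives
$$D(\chi)\ll\log Q\int_\R\left|L\left(\pi\otimes\chi,\tfrac12+x_0+i(T+y)\right)\right|e^{-\Delta y^2}dy .$$
For $|y|\ge\log_2Q$ we have $e^{-\Delta y^2}\le Q^{-|y|}$, so this range contributes $O(1)$ by the convexity bound \eqref{convex}. Hence
$$\left|L\left(\pi\otimes\chi,\tfrac12+x_0+i(T+y)\right)\right|\gg M/\log Q$$
for some $|y|\le\log_2Q$. Apply Lemma \ref{ray} to $F(s)=L(\pi\otimes\chi,\frac12+i(T+y)+s)$, with $B=O(1)$ and $C=Q^{O(1)}$. We obtain $t=T+O(\log_2Q)$ at which $L(\pi\otimes\chi,\frac12+it)$ has argument $\theta$ and modulus $\gg M/(\log Q)^3$. Since $\cL(N)\sim\sqrt{\kappa-\xi}\,\cL(q)$, the theorem follows on taking $\xi$ small.
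\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $L_\chi=L(\pi\otimes\chi,\frac12)$. By \eqref{afe} we have $L_\chi=\omega(\chi)\overline{L_\chi}$, so $\omega(\chi)=e^{2i\arg L_\chi}$ when $L_\chi\ne0$. Choose $\theta$ and $0<\eta<\pi/4$ with $[\theta-\eta,\theta+\eta]\subset I$. Let $\psi(x)=\sum_k\psi_ke^{ikx}$ be smooth, even, non-negative and supported in $[-2\eta,2\eta]$ modulo $2\pi$, with $\psi_0=1$. Then $\psi_{-1}>0$. Put $\Psi(\chi)=\psi(\arg\omega(\chi)-2\theta)$. Proposition \ref{prop1} gives
\begin{align*}
\E[W\Psi L_\chi]&=\sum_k\psi_ke^{-2ik\theta}\left(\E[W\omega^kD]+\overline{\E[W\omega^{-k-1}D]}\right)\\
&=(1+\psi_{-1})e^{i\theta}M+O(1).
\end{align*}
As $\E[W\Psi]\ll1$, there is a character with $\Psi(\chi)>0$ and $\Re(e^{-i\theta}L_\chi)\gg M$. The first condition puts $\arg L_\chi$ within $\eta$ of $\theta$ or of $\theta+\pi$, and the second excludes $\theta+\pi$.

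In (B) we have $\cL(N)\sim\sqrt{1/8-\xi}\,\cL(q)$. For small $\xi$, every set of at least $Q^{1/4}$ primes in $[Q,2Q]$ therefore contains one for which \eqref{central} can be met. This proves (i). In (C) we have $\ell q\asymp Q^{6/5}$, so $\cL(N)\sim\sqrt{1/12-5\xi/6}\,\cL(\ell q)$. This proves (ii).
\end{proof}

\subsection{Notations}
Implied constants and the terms $o(1)$ may depend on $\pi,\kappa,\xi,I$ and $\epsilon$, but not on $\theta,T$ or $\cQ$. The letter $\epsilon$ denotes a small positive number and $A$ a positive constant; neither need be the same at each occurrence. We write $\delta_{\mathcal S}$ for the indicator of a statement $\mathcal S$, and $e(x)=e^{2\pi ix}$. Characters and congruences are extended to fractions whose numerator and denominator are prime to the modulus. We let $\cA$ be the set of fractions $u/v$ with $1\le u,v\le\exp((\log Q)^2)$ such that every prime factor of $uv$ is less than $Q^{1/5}$.

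\section{Preliminary lemmas}

We first list the facts about $\pi$ that we use. Put $\vartheta=1/(n^2+1)$. By \cite{LRS,MS}, the factor $\gamma(s)$ is holomorphic for $\Re s>\frac12-\vartheta$, and
\begin{equation}\label{lrs}
\lambda(p)\ll p^{1/2-\vartheta}.
\end{equation}
Shifting contours shows, for every $B>0$ and $j\ge1$, that
\begin{equation}\label{Phi}
\Phi(y)=1+O(y^{\vartheta/2}),\quad \Phi(y)\ll_B y^{-B},\quad y^j\Phi^{(j)}(y)\ll_{j,B}\min(y^{\vartheta/2},y^{-B}).
\end{equation}
Rankin--Selberg theory gives
\begin{equation}\label{rs}
\sum_{m\le x}|\lambda(m)|^2\ll x ,
\end{equation}
so $L(\pi\otimes\chi,s)\ll1$ for $\Re s\ge5/4$. If $\chi$ is primitive of modulus $q>1$ prime to $q_\pi$, then $L(\pi\otimes\chi,s)$ is entire and
\begin{equation}\label{convex}
L(\pi\otimes\chi,s)\ll(q(2+|\Im s|))^A\qquad(\Re s\ge-\tfrac12).
\end{equation}
The same bound holds for $q=1$ when $|\Im s|$ is large. Finally,
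\begin{equation}\label{pnt}
\sum_{p\le x}|\lambda(p)|^2\log p\sim x,\qquad\text{and hence}\qquad\sum_{p\le x}b_p\sim\log_2x .
\end{equation}
This is the prime number theorem for $\pi\times\tilde\pi$, with the higher prime powers removed by Hypothesis H. That hypothesis was proved by Rudnick and Sarnak \cite{RS} for $n\le3$ and by Jiang \cite{Jiang} for all $n$.

\begin{lemma}\label{adm}
The set of admissible $N$ is unbounded. If \eqref{fourth} holds, every large $N$ is admissible.
\end{lemma}

\begin{proof}
Suppose that $\Sigma(J)<(1-3\xi)(\log J)/J$ for all $J\ge J_0\ge3$. Then
\begin{equation}\label{contra}
\int_{J_0}^Y\Sigma(J)\frac{dJ}{\log J}\le(1-3\xi)\log Y .
\end{equation}
Put $x_p=\log(1/b_p)$ and let $Y_0$ be a large constant. A prime with $Y_0\le x_p\le Y$ belongs to $\cP$ whenever $x_p^\xi\le x_p-J\le\frac12x_p^{1-\xi}$. Its contribution to the integral is therefore at least
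$$b_p\,\frac{(1-2\xi)\log x_p-\log2}{\log x_p}\ge\left(1-\tfrac52\xi\right)b_p .$$
By \eqref{lrs}, only finitely many primes have $x_p<Y_0$. The primes $p\le e^Y$ with $x_p>Y$ have $\sum b_p\le1$. By \eqref{pnt} the integral is thus at least $(1-\frac52\xi+o(1))\log Y$, which contradicts \eqref{contra}.

Now assume \eqref{fourth}, and consider the primes with $2J^\xi\le\log p-J\le\frac12J^{1-\xi}$. By \eqref{pnt}, each unit interval of values of $\log p$ in this range has $\sum b_p\sim1/J$. Summing over the range gives
$$\sum\frac{b_p}{\log p-J}\sim(1-2\xi)\frac{\log J}{J}.$$
With $A$ as in \eqref{fourth}, the primes with $|\lambda(p)|^2\notin[J^{-A-2},J^{A+2}]$ contribute $O(J^{-2})$. The others satisfy $j_p=\log p-J+O(\log J)\sim\log p-J$ and lie in $\cP$. So $N$ is admissible when it is large.
\end{proof}

\begin{lemma}\label{size}
Let $P=\prod_{p\in\cP}p$. Every $p\in\cP$ has $\log p\ll J$, and
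$$\Sigma(J)\le\sum_{p\in\cP}b_p\ll\log J,\qquad|\cP|\le(\log N)^{1+o(1)},\qquad\sum_{p\in\cP}\frac{|\lambda(p^2)|^2}{p^2}\ll J .$$
Moreover
\begin{equation}\label{total}
\sum_{m\mid P^2}|\lambda(m)|\,m^{-1/2+1/J^2}\le\exp\left((\log N)^{1/2+o(1)}\right).
\end{equation}
\end{lemma}

\begin{proof}
For $p\in\cP$ we have $\exp(-J-J^{1-\xi})\le b_p\ll p^{-2\vartheta}$, so $\log p\ll J$. The first and third estimates now follow from \eqref{pnt} and \eqref{rs}. The second follows from the first and the lower bound for $b_p$. Since $p^{2/J^2}\le2$, the logarithm of the sum in \eqref{total} is at most
$$2\sum_{p\in\cP}\left(\sqrt{b_p}+\frac{|\lambda(p^2)|}p\right)\ll(J|\cP|)^{1/2},$$
by the Cauchy--Schwarz inequality.
\end{proof}

The next lemma takes the place of positivity. For $a\in\cA$ and an integer $m\ge1$ put
$$E_a(m):=\frac1{|\cQ|}\sum_{q\in\cQ}\left|\frac2{\varphi(\ell q)}\sideset{}{^+}\sum_{\chi\bmod\ell q}\chi(m)\bar\chi(a)-\delta_{m=a}\right|.$$

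\begin{lemma}\label{orth}
Let $a\in\cA$ and $X\le Q^{10}$. For $m\le X$ we have $E_a(m)\ll(\log Q)/|\cQ|$, unless $m=a$ and $\ell>1$, in which case $E_a(m)\ll1/\ell$. Furthermore
$$\sum_{\substack{m\le X\\ m\ne a}}E_a(m)^2\ll\frac{\log Q}{|\cQ|}\left(1+\frac X{\ell Q}\right).$$
\end{lemma}

\begin{proof}
By orthogonality,
$$\frac2{\varphi(\ell q)}\sideset{}{^+}\sum_{\chi\bmod\ell q}\chi(m)\bar\chi(a)=\sum_\pm\prod_{p\mid\ell q}\left(\delta_{m\equiv\pm a\,(p)}-\frac{\delta_{p\nmid m}}{p-1}\right).$$
This settles the case $m=a$.

Let $m\ne a=u/v$, and let $d_\pm(m)$ be the proportion of $q\in\cQ$ that divide $mv\mp u$. This integer is non-zero and has logarithm $O((\log Q)^2)$ in absolute value. It therefore has $O(\log Q)$ prime factors in $\cQ$, and $d_\pm(m)\ll(\log Q)/|\cQ|$. Put $h_\pm(m)=1$ if $m\equiv\pm a\pmod\ell$, and $h_\pm(m)=1/\ell$ otherwise. Then
$$E_a(m)\ll\sum_\pm h_\pm(m)\left(d_\pm(m)+Q^{-1}\right),$$
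which gives the pointwise bound.

The sum of $h_\pm^2$ over $\ell$ consecutive terms of a progression of difference $1$ or $q$ is $O(1)$. Hence
$$\sum_{m\le X}h_\pm(m)^2\ll1+\frac X\ell,\qquad \sum_{\substack{m\le X\\ m\neq a}}h_\pm(m)^2d_\pm(m)\ll1+\frac X{\ell Q}.$$
Together with the bound for $d_\pm(m)$ and $|\cQ|\ll Q$, these give the mean square estimate.
\end{proof}

For a prime $p$ and an integer $r\ne0$ define
$$K_r(m;p):=\frac{\sqrt p}{p-1}\sum_{\substack{\chi\bmod p\\ \chi\ne\chi_0}}g(\chi)^r\chi(m).$$

\begin{lemma}\label{kloos}
We have $K_r(m;p)\ll|r|$. Suppose that $|r|\ge2$ and $p\nmid b$.
\begin{enumerate}
\item[(i)] The sum $\sum_{m\bmod p}K_r(bm;p)e(hm/p)$ is $O(|r|\sqrt p)$, and vanishes if $p\mid h$.
\item[(ii)] Let $\pi$ be as in Theorem \ref{thm2}(i), and let $\phi$ be smooth and supported in $[1,2]$, with $\phi^{(j)}\ll_j1$. Then for $Y\ge1/2$,
$$\sum_m\lambda(m)K_r(bm;p)\phi(m/Y)\ll|r|^Ap^{3/8+\epsilon}\,Y^{1/2}(1+Y/p)^{1/2}.$$
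\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Kl_r(\cdot\,;p)$ be the normalized hyper-Kloosterman sum. For $r>0$ and $p\nmid m$, opening the Gauss sums gives
\begin{align*}
K_r(m;p)&=\Kl_r(m^{-1};p)+O(1/p),\\
K_{-r}(m;p)&=\Kl_r((-1)^rm;p)+O(1/p).
\end{align*}
Both functions vanish when $p\mid m$. The first assertion is thus Deligne's bound $|\Kl_r|\le r$. By the definition of $K_r$, the sum in (i) is zero if $p\mid h$, and equals $\sqrt p\,K_{r+1}(b/h;p)$ otherwise. This proves (i).

For (ii) we use the theorem of Fouvry, Kowalski and Michel \cite[Theorem 1.2]{FKM}. It states that an isotypic trace function $K$ modulo $p$ satisfies
$$\sum_m\lambda(m)K(m)\phi(m/Y)\ll\operatorname{cond}(K)^Ap^{7/8+\epsilon}(Y/p)^{1/2}(1+Y/p)^{1/2}.$$
The Kloosterman sheaf of rank $|r|\ge2$ is geometrically irreducible and has conductor $|r|+3$ \cite[Chapter 4]{Katz}. The same holds for its pullbacks by $m\mapsto b'm^{\pm1}$ with $p\nmid b'$, so the theorem applies to them. By \eqref{rs}, the terms $O(1/p)$ and the multiples of $p$ contribute $O(|r|Yp^{-1/2})$, which is acceptable.
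\end{proof}

The last lemma fixes the argument. It is a local form of Koebe's estimate for functions that omit a ray. We localize with a doubly exponential kernel of the kind used by Ramachandra, chosen to be positive on the imaginary axis.

\begin{lemma}\label{ray}
Let $B\ge1$, $C\ge e^2$ and $H=\log(4+4\log C)$. Let $F(x+iy)$ be holomorphic near the rectangle $|x|\le1$, $|y|\le2H$. Suppose that $|F|\le C$ on this rectangle, and $|F|\le B$ on the part where $x\ge3/4$. If $0\le x_0\le1$ and $|F(x_0)|\ge500B(\log C)^2$, then for every $\theta$ there is $|y|\le2H$ with
$$\arg F(iy)\equiv\theta\pmod{2\pi},\qquad|F(iy)|\ge\frac{|F(x_0)|}{150(\log C)^2}.$$
\end{lemma}

\begin{proof}
Let $\rho=|F(x_0)|/(150(\log C)^2)$, so that $\rho>eB$. Suppose that $F(iy)$ avoids the ray $\Gamma=e^{i\theta}[\rho,\infty)$ for all $|y|\le2H$.

Put $\Omega(s)=\exp(1-\cos s)$, so that $|\Omega(x+iy)|=\exp(1-\cos x\cosh y)$. For $|x|\le1$ we have
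$$0<\Omega(iy)\le1,\qquad \Omega(x)\ge1,\qquad|\Omega(x+iy)|\le e,\qquad|\Omega(x\pm iH)|\le1/C .$$
Fix $|y_0|\le H$, and consider $G(s)=F(s+iy_0)\Omega(s)$ on the rectangle $0\le x\le1$, $|y|\le H$. On the left side $G$ avoids $\Gamma$, because $0<\Omega\le1$ there. On the other three sides $|G|\le eB<\rho$. The winding number of the image of the boundary is thus the same about all points of $\Gamma$, and it is zero about distant points. By the argument principle, $G$ omits $\Gamma$ on the whole rectangle.

It follows that $h=(\rho-e^{-i\theta}G)^{1/2}$ is holomorphic inside the rectangle and has positive real part. The Schwarz--Pick lemma on the disc with diameter $[0,1]$ gives
$$\frac{|h'(x)|}{|h(x)|}\le\frac{|h'(x)|}{\Re h(x)}\le\frac1{x(1-x)}\qquad(0<x<1).$$
Integrating, we get $|h(x)|\le3|h(3/4)|/x$ for $0<x\le3/4$. As $|h(3/4)|^2\le2\rho$, we conclude that
\begin{equation}\label{koebe}
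|F(x+iy_0)|\le19\rho/x^2\qquad(0<x\le1,\ |y_0|\le H),
\end{equation}
the range $x\ge3/4$ being trivial.

Let $x_1=1/\log C$. If $x_0\ge x_1$, then \eqref{koebe} contradicts the definition of $\rho$. Otherwise apply the maximum principle to $F(s)\Omega(s)C^s$ on the rectangle $-1\le x\le x_1$, $|y|\le H$. Its modulus is at most $19e^2\rho(\log C)^2$ on the right side, by \eqref{koebe}, and at most $e$ on the other sides. Hence $|F(x_0)|\le141\rho(\log C)^2$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Lemma \ref{ray} to $F(s)=L(\pi,\frac12+it+s)$, with $B=O(1)$ and $C=t^{O(1)}$. This gives the first assertion.

The theorem of \cite{BT} states that $\max_{T^\beta\le t\le T}|\zeta(\frac12+it)|\ge\exp(c\cL(T))$ for $c<\sqrt{2(1-\beta)}$ and large $T$. Use it with $T/2$ in place of $T$ and with slightly larger $\beta$ and $c$, and then apply the first assertion.
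\end{proof}

\section{Computing the resonating weight}

We build the weight on the torus of points $z=(z_p)_{p\in\cP}$ with $|z_p|=1$, equipped with its Haar probability measure. For $a=\prod_{p\in\cP}p^{k_p}$ with $k_p\in\Z$, write $z(a)=\prod z_p^{k_p}$. Put $Z=\exp((\log N)^{2/3})$.

\begin{prop}\label{prop2}
Let $N$ be large and admissible. There are $M\ge\exp((\sqrt2-4\xi)\cL(N))$ and a non-negative trigonometric polynomial $\sum_aw(a)\overline{z(a)}$, with $w$ supported in $\cA$, such that
\begin{equation}\label{l1}
|w(a)|\le1,\qquad\sum_a|w(a)|\le N .
\end{equation}
Moreover, if $U(m)\ll1$ for all $m\geq1$, and $U(m)=1+O(1/Z)$ for $m\le Z$, then
\begin{equation}\label{diag}
\sum_{m\ge1}\frac{\lambda(m)w(m)}{\sqrt m}U(m)=e^{i\theta}M+o(1).
\end{equation}
\end{prop}

The rest of this section is the proof. Sums and products over $p$ run over $\cP$.

\subsection{The Euler product}
Define
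$$r_p:=\left(\frac{(1-\xi)\log N}{2\Sigma(J)}\right)^{1/2}\frac{\sqrt{b_p}}{j_p}.$$
We have $b_p\log N=e^{-j_p}$ and $1/J\le\Sigma(J)\ll\log J$. Therefore
\begin{equation}\label{rp}
\log(1/r_p^2)=j_p+O(\log J)=(1+o(1))j_p,\qquad r_p\le\exp(-J^\xi/3).
\end{equation}
Directly from the definition,
\begin{equation}\label{cost}
\sum_p2r_p^2j_p=(1-\xi)\log N,
\end{equation}
and, since $N$ is admissible,
\begin{equation}\label{gain}
V:=\sum_p2r_p\sqrt{b_p}=\sqrt{2(1-\xi)\Sigma(J)\log N}\ge(\sqrt2-3\xi)\cL(N).
\end{equation}

For $|\alpha|\le\pi/2$ let $u_p=e^{-i\alpha}\lambda(p)/|\lambda(p)|$, and set
$$R^*(z):=\prod_p\frac{1+r_p(u_pz_p+\overline{u_pz_p})}{\sqrt{1+2r_p^2}}=:\sum_ac_az(a).$$
This function is real and $\|R^*\|_2=1$. Let $w^*(a)=\int R^*(z)^2z(a)\,dz$. Squaring each factor, we find
$$M^*:=\sum_{m\ge1}\frac{\lambda(m)w^*(m)}{\sqrt m}=\prod_p\left(1+\frac{2r_p\sqrt{b_p}\,e^{i\alpha}+r_p^2\bar u_p^2\lambda(p^2)/p}{1+2r_p^2}\right).$$
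Each factor is $1+o(1)$. By Cauchy--Schwarz, \eqref{rp}, \eqref{cost} and Lemma \ref{size},
$$\sum_pr_p^2\frac{|\lambda(p^2)|}p\ll\exp(-J^\xi/3)\sqrt{J\log N}=o(V).$$
The sum of the principal logarithms of the factors is therefore $(e^{i\alpha}+o(1))V$, uniformly in $\alpha$. It is continuous in $\alpha$, so we may choose $\alpha$ to make its imaginary part equal to $\theta$. Since $V\to\infty$, this forces $\alpha=o(1)$. With this choice,
$$M^*=e^{i\theta}M,\qquad M=\exp((1+o(1))V),$$
and \eqref{gain} gives the required lower bound for $M$.

\subsection{The truncation}
We keep only the large coefficients of $R^*$. Let
$$R(z):=\sum_{|c_a|^2\ge1/N}c_az(a),\qquad w(a):=\int R(z)^2z(a)\,dz .$$
Since $c_{1/a}=\overline{c_a}$, the function $R$ is real, and so $\sum_aw(a)\overline{z(a)}=R(z)^2\ge0$. We have $\|R\|_2\le1$, and the retained coefficients satisfy $\sum|c_a|\le\sqrt N\sum|c_a|^2\le\sqrt N$. This proves \eqref{l1}. Both $w$ and $w^*$ are supported on fractions whose numerator and denominator divide $P^2$. These lie in $\cA$ by Lemma \ref{size}.

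By Rankin's trick,
$$\|R^*-R\|_2^2\le N^{-1/J}\sum_a|c_a|^{2-2/J}=N^{-1/J}\prod_p\frac{1+2r_p^{2-2/J}}{(1+2r_p^2)^{1-1/J}} .$$
As $j_p\to\infty$ and $j_p/J\to0$ uniformly on $\cP$, \eqref{rp} shows that the factor at $p$ is at most
$$(1+2r_p^2)^{1/J}\left(1+2r_p^2(r_p^{-2/J}-1)\right)\le\exp\left((1+o(1))\frac{2r_p^2j_p}J\right).$$
By \eqref{cost} we obtain $\|R^*-R\|_2^2\le N^{-(\xi+o(1))/J}$. Hence, for every $a$,
$$|w(a)-w^*(a)|\le2\|R^*-R\|_2\le N^{-\xi/(3J)} .$$
The assumptions on $U$ imply $U(m)-1\ll(m/Z)^{1/J^2}$ for all $m$. So by \eqref{total}, the left side of \eqref{diag} differs from $M^*$ by
$$\ll\left(N^{-\xi/(3J)}+Z^{-1/J^2}\right)\exp\left((\log N)^{1/2+o(1)}\right)=o(1).$$
This completes the proof of Proposition \ref{prop2}.

\section{The untwisted moment}

We evaluate $R^2$ at $z_p=\chi(p)p^{-iT}$. That is, we set
\begin{equation}\label{W}
W(\chi):=\sum_aw(a)a^{iT}\bar\chi(a)\ge0 .
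\end{equation}
In this section we prove \eqref{mom0}. In every setting $|\cQ|\ge Q^\nu$. Lemma \ref{orth} with $m=1$, together with \eqref{l1}, gives
$$\E[W]\ll1+\frac{N\log Q}{|\cQ|}\ll1 .$$

Let $U(m)$ be the mean of $U_q(m)$ over $q\in\cQ$. For $a\in\cA$ we have
\begin{equation}\label{first}
\E[\bar\chi(a)D]=\delta_{a\in\Z}\frac{\lambda(a)U(a)}{a^{1/2+iT}}+O\left(\sum_{m\geq1}\frac{|\lambda(m)|}{\sqrt m}E_a(m)\max_{q\in\cQ}|U_q(m)|\right).
\end{equation}
We claim that the error term is $O(Q^{-\nu+\epsilon})$, and that $U$ satisfies the assumptions of Proposition \ref{prop2}. Granting this, \eqref{l1}, \eqref{diag} and \eqref{W} give
$$\E[WD]=e^{i\theta}M+o(1)+O(NQ^{-\nu+\epsilon}).$$
Since $N=Q^{\nu-\xi}$, this proves \eqref{mom0}. It remains to check the claim.

\subsection{Setting (A)}
The integral \eqref{UA} is the probability that a Gaussian variable of mean $\Delta$ and variance $2\Delta$ exceeds $\log m$, so $0\le U\le1$. Estimating it on the lines $\Re s=1$ and $\Re s=-1/2$ gives
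$$U(m)\ll e^{2\Delta}/m,\qquad U(m)=1+O(\sqrt m\,e^{-\Delta/4}).$$
The second estimate shows that $U(m)=1+O(1/Z)$ for $m\le Z$. In \eqref{first} we use the first estimate and \eqref{rs}, with Lemma \ref{orth} for $m\le Q^{10}$ and the trivial bound $E_a(m)\le2$ for larger $m$. The error term is then
$$\ll e^{2\Delta}\left(\frac{\log Q}{|\cQ|}+Q^{-5}\right)\ll Q^{-\kappa+\epsilon}.$$

\subsection{Settings (B) and (C)}
The assumptions on $U$ follow from \eqref{Phi}, since $Z=Q^{o(1)}$. By \eqref{Phi} again, the terms with $m>X:=(\ell Q)^{n/2}Q^\epsilon$ are negligible. In (B) we have $X=Q^{1+\epsilon}$ and $|\cQ|\ge Q^{1/4}$. In (C) we have $X/(\ell Q)\ll Q^{3/5+\epsilon}$ and $|\cQ|\gg Q^{4/5-\epsilon}$. In both cases Lemma \ref{orth} gives
$$\sum_{m\le X}E_a(m)^2\ll Q^{-2\nu+\epsilon}.$$
The claim follows from Cauchy--Schwarz and \eqref{rs}.

\section{The twisted moments}

We now prove \eqref{momk}. By \eqref{l1} and \eqref{W}, it suffices to show that
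\begin{equation}\label{goal}
\E[\bar\chi(a)\omega^kD]\ll|k|^AQ^{-\nu+\epsilon}\qquad(a\in\cA,\ k\ne0).
\end{equation}
Put $r=nk$, so that $|r|\ge2$.

\subsection{Degree two}
By \eqref{afe},
$$\frac2{q-1}\sideset{}{^+}\sum_{\chi\bmod q}\bar\chi(a)\omega(\chi)^kD(\chi)=\frac{\eta_q^k}{\sqrt q}\sum_\pm\sum_m\frac{\lambda(m)}{\sqrt m}K_r(\pm bm;q)U_q(m),$$
where $b\equiv q_\pi^k/a\pmod q$. Split the sum over $m$ by a smooth partition of unity, and apply Lemma \ref{kloos}(ii) and \eqref{Phi} to each piece. The right side is $O(|k|^Aq^{-1/8+\epsilon})$, which proves \eqref{goal} in setting (B).

\subsection{Degree three}
Write $\chi=\chi_1\chi_2$, with $\chi_1$ modulo $\ell$ and $\chi_2$ modulo $q$. Then $g(\chi)=\chi_1(q)\chi_2(\ell)g(\chi_1)g(\chi_2)$, and so
$$\frac2{\varphi(\ell q)}\sideset{}{^+}\sum_{\chi\bmod\ell q}\bar\chi(a)\omega(\chi)^k\chi(m)=\frac{\eta_q^k}{\sqrt{\ell q}}\sum_\pm K_r(\pm bm;\ell)K_r(\pm f_qm;q),$$
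where
$$b\equiv q_\pi^kq^r/a\pmod\ell,\qquad f_q\equiv q_\pi^k\ell^r/a\pmod q .$$
Because $\cQ$ lies in one class modulo $\ell$, the residue $b$ does not depend on $q$. The factor $K_r(\pm bm;\ell)\ll|r|$ can thus be taken outside the average over $q$.

As before, the terms with $m>X\asymp Q^{9/5+\epsilon}$ are negligible. By Cauchy--Schwarz and \eqref{rs}, the square of the modulus of what remains of the left side of \eqref{goal} is
\begin{equation}\label{cs}
\ll\frac{r^2\log Q}{\ell Q}\sum_\pm\sum_{m\le X}\left|\frac1{|\cQ|}\sum_{q\in\cQ}\eta_q^k\sqrt{\frac Qq}\,K_r(\pm f_qm;q)U_q(m)\right|^2 .
\end{equation}
Expand the square as a sum over $q,q'\in\cQ$. The terms $q=q'$ contribute $O(r^2X/|\cQ|)=O(r^2Q^{1+\epsilon})$ to the sum over $m$.

For $q\ne q'$, the function
$$m\mapsto K_r(\pm f_qm;q)\overline{K_r(\pm f_{q'}m;q')}$$
has period $qq'$. By Lemma \ref{kloos}(i) and the Chinese remainder theorem, its complete sums against additive characters modulo $qq'$ are $O(r^2Q)$, and its sum over a period is zero. By completion, its sum over any interval is $O(r^2Q\log Q)$. The weight $U_q\overline{U_{q'}}$ has bounded variation by \eqref{Phi}, so the same bound holds with this weight inserted.

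Hence \eqref{cs} is $O(r^4Q^\epsilon/\ell)=O(k^4Q^{-1/5+\epsilon})$. This proves \eqref{goal} in setting (C), and Proposition \ref{prop1} follows.

\end{document}
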